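\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage{natbib}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sV}{\mathsf{V}}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{A critical a priori bound for a surface growth model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a scale-invariant a priori estimate for arbitrarily large solutions of the one-dimensional surface growth model, although its energy is supercritical. On small scales the $BMO$ seminorm and the scaled dissipation are bounded by universal constants, so a smooth solution can only blow up in a Type I way. For all $L_2$ data we construct global suitable weak solutions with these bounds. They satisfy the energy equality, and their singular set has biparabolic dimension less than one.
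\end{abstract}

\section{Introduction}
The subject of this paper is the surface growth model (SGM)
\begin{equation}\label{SGM}
v_t+v_{xxxx}=-\p_{xx}(v_x)^2
\end{equation}
for the height $v$ of a film grown by molecular beam epitaxy; see the survey of \cite{BR15}. Its theory has followed that of the 3D Navier--Stokes equations. There are global weak solutions \citep{SW}, local and small-data smooth solutions in critical spaces \citep{BR09,BR12}, a Serrin condition \citep{O}, and a partial regularity theory \citep{OR,BOS,WHWZ,CLW}. Whether smooth solutions can blow up is open; see \cite{Lee} for a recent account.

We write $z=(x,t)$, $B_R(x)=(x-R,x+R)$ and $Q_R(z)=B_R(x)\times(t-R^4,t]$. The centre is omitted when it is the origin, and $Q=Q_1$. For an interval $J$ put
\[
(f)_J=\fint_Jf,\qquad \osc(f,J)=\fint_J|f-(f)_J|,\qquad [f]_J=\sup_{J'\subset J}\osc(f,J'),
\]
so that $[f]_J$ is the $BMO$ seminorm. We let $[v]_{Q_R(z)}$ be the supremum of $[v(t')]_{B_R(x)}$ over $t'\in(t-R^4,t]$. The letters $C,c$ denote positive universal constants, unless a subscript shows a dependence. Weak solutions are understood as in \cite{BOS}.

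\begin{definition}
An \emph{energy weak solution} with datum $v_0\in L_2(\RR)$ is a distributional solution of the Cauchy problem for \eqref{SGM} on $\RR\times(0,\infty)$ such that, for almost every $t$,
\begin{equation}\label{EI}
\|v(t)\|_2^2+2\int_0^t\|v_{xx}\|_2^2\le\|v_0\|_2^2 .
\end{equation}
A distributional solution with $v\in L_\infty L_2$ and $v_{xx}\in L_2L_2$ on a cylinder is \emph{suitable} there if
\begin{equation}\label{LEI}
\frac12\int v^2\phi\,(t)+\int^t\!\!\!\int v_{xx}^2\phi\le\int^t\!\!\!\int\Big(\frac12(\phi_t-\phi_{xxxx})v^2+(2-v)v_x^2\phi_{xx}-\frac53v_x^3\phi_x\Big)
\end{equation}
for almost every $t$, whenever $\phi\ge0$ is smooth and vanishes near the parabolic boundary.
\end{definition}
We always take the representative of an energy weak solution that is weakly continuous into $L_2$. It is strongly continuous at $t=0$ \citep[Remark 1.2]{BOS}.

\subsection{Supercriticality}
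If $v$ solves \eqref{SGM}, so does $v(\lambda x,\lambda^4t)$. This scaling preserves $[v]_{Q_R}$, as well as
\[
I(z,R)=\frac1{R^2}\int_{Q_R(z)}|v_x|^3,\qquad \cE(z,R)=\frac1R\int_{Q_R(z)}\big(v_{xx}^2+v_x^4\big),
\]
and $I\le C\cE^{3/4}$. The energy is supercritical: \eqref{EI} allows oscillations of size $R^{-1/2}$ on scale $R$. The Lyapunov functionals $\int e^{\beta v}$, $0<\beta<2$, of \cite{SW} and \cite{BR09} scale in the same way. To our knowledge, scale-invariant bounds for large solutions have so far appeared only as hypotheses.

The closest work is that of \citet[Theorem 1.6 and Corollary 1.7]{BOS}. They show that $v_x$ is locally integrable with an exponent above $10/3$ if $I$ is assumed bounded. They also prove the following criterion, which we use only for the corollaries.

\begin{theorem}[Burczak--O\.za\'nski--Seregin]\label{thm:BOS}
There are $\eps_*,C_*>0$ with the following property. If $v$ is suitable on $Q_R(z)$ and $I(z,R)\le\eps_*$, then $|v_x|\le C_*/R$ on $Q_{R/2}(z)$, the H\"older norm of $v_x$ there is bounded in terms of $R$, and $v$ is smooth on $Q_{R/8}(z)$.
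\end{theorem}

\subsection{Result}
We show that the scale-invariant quantities are bounded a priori, and that on small scales the bounds do not depend on the solution.

\begin{theorem}\label{thm:main}
There are universal constants $A_*,M_*,\alpha>0$ such that the following holds.\\
(i) (a priori bound) Let $v$ be a smooth solution of \eqref{SGM} on $Q$ and let $N=\sup_t\int_{-1}^1|v(t)|$. Then for all $z\in Q_{1/2}$ and $R\le1/16$
\begin{equation}\label{main}
[v]_{Q_R(z)}\le A_*+CNR^\alpha,\qquad \cE(z,R)\le C(1+NR^\alpha)^5 .
\end{equation}
(ii) (global solutions) Every $v_0\in L_2(\RR)$ is the datum of an energy weak solution that is suitable on every cylinder and has the following property. For each $\tau>0$ there is $R_\tau>0$, depending only on $\tau$ and $\|v_0\|_2$, such that
\begin{equation}\label{main2}
[v]_{Q_R(z)}\le2A_*,\qquad \cE(z,R)\le M_*\qquad\text{for }z\in\RR\times[\tau,\infty),\ R\le R_\tau .
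\end{equation}
\end{theorem}

Let $\mathcal S$ be the set of points that have no neighbourhood on which $v$ is smooth.

\begin{corollary}\label{cor:hi}
The solution in (ii) satisfies \eqref{EI} with equality for every $t$. Moreover, there is a universal $\delta>0$ such that, for every $\tau>0$, $v_x\in L_{4+\delta}(\RR\times(\tau,\infty))$ and $\mathcal S\cap\{t\ge\tau\}$ can be covered by $O(R^{\delta-1})$ cylinders of radius $R$ as $R\to0$.
\end{corollary}

\begin{corollary}\label{cor:anc}
Let $v$ be a smooth solution on $\RR\times[0,T)$ that is bounded in $L_2$. Suppose that $v_x$ is bounded on $\RR\times[0,T']$ for every $T'<T$, but not on $\RR\times[0,T)$. Then there is a smooth solution $V$ on $\RR\times(-\infty,0]$ with $|V_x|\le2$, $|V_x(0,0)|=1$ and $[V(t)]_\RR\le A_*$ for all $t$.
\end{corollary}

Some comments are in order.
\begin{itemize}
\item The energy controls $N$, so \eqref{main} holds uniformly up to a first blow-up time. Every singularity at that time is therefore of Type I in the scaled energy sense used for the Navier--Stokes equations by \cite{AB}.
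\item For the solutions in (ii), the boundedness of $I$ assumed by \cite{BOS} holds automatically away from $t=0$. The bounds on $\mathcal S$ in \cite{OR} and \cite{BOS} are $\mathcal P^1(\mathcal S)=0$, for the biparabolic Hausdorff measure, and box-counting dimension at most $7/6$. Corollary \ref{cor:hi} brings both dimensions below one.
\item The steady states $x$ and $\log\cosh x$ have bounded slope, so a slope bound alone admits no Liouville theorem. They do not belong to $BMO$. Corollary \ref{cor:anc} reduces global regularity to a Liouville problem, in the spirit of \cite{KNSS}, in one fixed ball of $BMO$.
\item We do not prove global smoothness, because $A_*$ is not small. Also, (ii) concerns the solutions that we construct, not every suitable weak solution.
\end{itemize}

The idea of the proof is as follows. An oscillation of large size $A$, divided by $A$ and viewed on its own time scale as in \cite{DiB}, solves
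\begin{equation}\label{gen}
v_t+\p_{xx}\big(\eps v_{xx}+v_x^2\big)=\gamma(t)v_{xx}
\end{equation}
with $\eps=1/A$ and $\gamma=0$. (We allow any continuous $\gamma\ge0$ for the sake of part (ii).) For $\eps=\gamma=0$ the slope solves the degenerate dispersive equation $u_t+(u^2)_{xxx}=0$; see \cite{ASWY} for evidence that such equations are ill-posed. We show that this limit equation nevertheless has \emph{subcritical} Lyapunov functionals. They are double integrals that measure how far $v(x)$ and $v(y)$ exceed the mean of $v$ over $(x,y)$. Thus the nonlinearity makes large oscillations decay from one scale to the next.

\section{Auxiliary tools}
We need some facts on $BMO$ and one algebraic inequality.

\subsection{Mean oscillation}
Fix $\varphi=\varphi_0^4$, where $0\le\varphi_0\in C_0^\infty(B_1)$ and $\varphi_0=1$ on $B_{3/4}$. Put $\langle f\rangle=\int f\varphi/\int\varphi$ and $\hat f=f-\langle f\rangle$. If $[f]_{B_1}\le1$, the John--Nirenberg inequality and a comparison of means on nested intervals give
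\begin{equation}\label{JN}
\|\hat f\|_{L_q(B_1)}\le C_q\quad(q<\infty),\qquad |(\hat f)_J|\le C\log(4/|J|)\quad(J\subset B_1).
\end{equation}
We also use a known multiplicative inequality \citep[cf.][]{Str}: if $[f]_{B_{2R}}\le A$, then
\begin{equation}\label{GN}
\int_{B_R}f_x^4\le CA^2\int_{B_{2R}}f_{xx}^2+CA^4R^{-3}.
\end{equation}
Indeed, let $\mathsf m$ be the maximal function of $f_{xx}1_{B_{2R}}$. Comparing $f_x$ with its mollification at scale $\rho\le R$ gives $|f_x|\le CA/\rho+C\rho\,\mathsf m$ on $B_R$. Optimising in $\rho$ yields $f_x^2\le CA\mathsf m+CA^2R^{-2}$, and \eqref{GN} follows.

\subsection{A pointwise inequality}
For $a,b\in\RR$ let $h=(a+b)/2$, $M=\max(a,b,0)$ and
\[
G=\tfrac19\big(a_+^9+b_+^9+8h_+^9\big),\qquad g=\tfrac45a_+^{10}+\tfrac{256}5h_+^{10}+4b_+^9h_+ .
\]
The function $G$ is convex and symmetric. We take the derivative of $\xi\mapsto\xi_\pm$ at $0$ to be $0$. With $X=a(\p_a+\p_b)$ and $s,p\in\RR$, define
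\begin{align*}
\mathcal C_s&=(X+s+1)\big((X+s-1)G_a-G_b\big),\\
\mathcal D_s&=\tfrac23p^4G_{aaa}-\tfrac53p^3(X+s)G_{aa}+p^2\mathcal C_s,\\
\mathcal L_sg&=(X+s+3)g-pg_a,\qquad \cN_s(a,b,p)=\mathcal D_s+\mathcal L_sg .
\end{align*}
In Section \ref{sec:two}, $\mathcal D_s$ will be a dissipation density and $\mathcal L_sg$ a total derivative. The device of adding total derivatives to reach a pointwise inequality is that of \cite{JM}.

The three summands of $G$ contribute to $\mathcal D_s$, in order,
\begin{gather*}
a_+^6p^2\big[\tfrac{112}3p^2-\tfrac{40}3(7+s)ap+(7+s)(9+s)a^2\big],\qquad -b_+^7p^2\big[8a+(s+1)b\big],\\
h_+^6p^2\big[\tfrac{112}3p^2-\tfrac{80}3(7a+sh)p+224a^2+64sah+4(s+1)(s-2)h^2\big].
\end{gather*}
Completing the squares, we get
\begin{equation}\label{N}
\begin{aligned}
\cN_s={}&a_+^6p^2\big[K(p-p_1)^2+k_1a^2\big]+h_+^6p^2\big[K(p-p_2)^2-\tfrac4{21}Y^2-k_2h^2\big]\\
&-b_+^7\big(8a+(s+1)b\big)p^2-Lp+U,
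\end{aligned}
\end{equation}
where
\begin{gather*}
K=\tfrac{112}3,\qquad Y=7a+sh,\qquad p_1=\tfrac5{28}(7+s)a,\qquad p_2=\tfrac5{14}Y=p_1+\tfrac5{28}(7a+sb),\\
k_1=\tfrac1{21}(7+s)(14-4s),\qquad k_2=\tfrac47s^2+4s+8,\qquad L=8a_+^9+256h_+^9+2b_+^91_{h>0},\\
U=\tfrac45(13+s)a_+^{10}+\tfrac{256}5h_+^9\big(10a+(s+3)h\big)+4b_+^8\big(9ah+ab+(s+3)bh\big)1_{h>0}.
\end{gather*}

\begin{lemma}[Pointwise inequality]\label{lem:alg}
For $s\in[1,2]$ and all $a,b,p,\tilde p\in\RR$,
\[
\cN_s(a,b,p)+\cN_s(b,a,\tilde p)\ge cM^{10}.
\]
\end{lemma}
The proof is in Appendix \ref{app:alg}. We need a version that is stable under perturbations. The function $G_a$ vanishes unless $|a|\le M$, and so
\begin{equation}\label{Gb}
\begin{gathered}
0\le G_{aaa}\le CM^6,\qquad G_{aa}+|XG_{aa}|\le CMG_{aaa},\\
G_a+G_b+|XG_a|+|X^2G_a|\le CM^8,\qquad |XG_b|\le C|a|M^7 .
\end{gathered}
\end{equation}
Let
\[
\cK=G_{aaa}p^4+G_{bbb}\tilde p^4+M^8\big(p^2+\tilde p^2+a^2+b^2\big).
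\]

\begin{corollary}\label{cor:alg}
There are $\eta>0$ and $\kappa\in(0,1/4)$ with the following property. Put $g^*=g-\eta a_-b_+^9$ and $\cN_s^*=\mathcal D_s+\mathcal L_sg^*$. If $|s-s_0|,|\tilde s-s_0|,|\sigma|,|\tilde\sigma|\le2\kappa$ for some $s_0\in[1,2]$, then
\[
\cN^*_s(a,b,p)-\sigma G_ap^2+\cN^*_{\tilde s}(b,a,\tilde p)-\tilde\sigma G_b\tilde p^2\ge c\,\cK .
\]
\end{corollary}
\begin{proof}
Let first $s\in[1,2]$. We claim that
\begin{equation}\label{crude}
\cN_s(a,b,p)\ge c\big(G_{aaa}p^4+M^8p^2\big)-CM^{10}.
\end{equation}
Both sides vanish if $M=0$, so by homogeneity we may take $M=1$. If $a\ge-1/2$, then $G_{aaa}\ge c$ and all coefficients in \eqref{N} are bounded, which gives \eqref{crude}. If $a<-1/2$, then $b=1$, the third term of \eqref{N} is at least $p^2$, and $L,U$ are bounded. The second term is at least $\frac K2h_+^6p^4-\frac1{10}p^2$, because $h\le1/4$ and $|Y|\le7$ where $h>0$. This proves \eqref{crude}.

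Next,
\[
-\mathcal L_s(a_-b_+^9)=1_{a<0}\big(9a^2b_+^8+((s+4)a-p)b_+^9\big)\ge8a_-^2M^8-C\big(M^8p^2+M^{10}\big).
\]
Take a convex combination of Lemma \ref{lem:alg} and \eqref{crude}, and then choose $\eta$ small. This gives the assertion for $s=\tilde s=s_0$ and $\sigma=\tilde\sigma=0$. By \eqref{Gb}, $|\p_s\cN^*_s|+G_ap^2\le C\cK$ for $s\in[0,3]$, so the general case follows for small $\kappa$.
\end{proof}

\section{Caccioppoli inequalities}\label{sec:cacc}
Throughout this section $v$ is a smooth solution of \eqref{gen} on $\overline Q$ with
\begin{equation}\label{norm}
[v]_Q\le1 .
\end{equation}
We write $J=B_{3/4}$ and $\hat v=v-\langle v(t)\rangle$. No constant depends on $\gamma\ge0$.

\subsection{The one-point inequality}
The next lemma localises the computation behind the functionals $\int e^{\beta v}$. As in \cite{GS} and \cite{BOS}, we subtract a time-dependent mean.

\begin{lemma}\label{lem:one}
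There is $\eps_1\in(0,1)$ such that for $0<\eps\le\eps_1$ and $t_0\in[-1,0)$
\[
\int_{t_0}^0\int_J\Big(\eps(1+\hat v_+^6)v_{xx}^2+(1+|\hat v|)^8v_x^2+\gamma v_x^2\Big)\le C\Big(1+\int_{t_0}^0\gamma\Big).
\]
\end{lemma}
\begin{proof}
Define $F$ by $F(0)=F'(0)=0$ and $F''(\xi)=2+\arctan\xi+\xi_+^6$. Then $F''\ge c(1+\xi_+^6)$ and $(1+\xi^2)^{-1}\le F'''\le CF''$. Below, $F$ and its derivatives are evaluated at $\hat v$. Integration by parts gives
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\int\varphi F&+\int\varphi\Big(\frac23F'''v_x^4+\eps F''v_{xx}^2+\gamma F''v_x^2\Big)
=-\int\Big(\frac53\varphi'F''v_x^3+\varphi''F'v_x^2\Big)\\
&-\eps\int\big(\varphi F'''v_x^2+2\varphi'F''v_x+\varphi''F'\big)v_{xx}+\gamma\int\varphi''F-\langle v\rangle'\int\varphi F'.
\end{align*}
By \eqref{JN}, every polynomial in $|\hat v|$ has a bounded integral over $B_1$. In particular $|\int\varphi F'|\le C$, and the equation gives $|\langle v\rangle'|\le C\int|\varphi''|v_x^2+C(1+\gamma)$.

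The term with the factor $\eps$ on the right is at most
\[
\frac\eps2\int\varphi F''v_{xx}^2+C\eps\int\Big(\varphi F'''v_x^4+\frac{\varphi'^2}\varphi F''v_x^2+\frac{\varphi''^2}{\varphi}F'^2\Big),
\]
and its quartic part is absorbed if $\eps_1$ is small. The functions $\varphi'^4/\varphi^3$ and $\varphi''^2/\varphi$ are bounded. Hence Young's inequality bounds each remaining term containing $v_x^2$ or $v_x^3$ by a small multiple of $\int\varphi F'''v_x^4$ plus the integral of a polynomial in $|\hat v|$. Thus
\[
\frac{\mathrm d}{\mathrm dt}\int\varphi F+c\int\varphi\big(F'''v_x^4+\eps F''v_{xx}^2+\gamma F''v_x^2\big)\le C(1+\gamma).
\]
Integrate in time, and use $0\le\int\varphi F\le C$ and $(1+|\hat v|)^8v_x^2\le F'''v_x^4+(1+|\hat v|)^{18}$.
\end{proof}

\subsection{The two-point inequality}\label{sec:two}
For $x<y$ in $J$ we set
\begin{equation}\label{ab}
r=y-x,\qquad a=v(y)-(v)_{(x,y)},\qquad b=v(x)-(v)_{(x,y)},\qquad M=\max(a,b,0).
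\end{equation}
The integral $\iint M^9r^{-2}$ is scale-invariant, so the following estimate is subcritical.

\begin{proposition}\label{prop:two}
For every $\theta\in(0,1)$ there is $\eps_\theta\in(0,\eps_1]$ such that for $0<\eps\le\eps_\theta$, at time $t=0$,
\[
\iint_{x,y\in B_{1/2},\ y-x\ge\theta}\frac{M^9}{r^{2+\kappa}}\dd x\dd y\le C .
\]
The constant $C$ does not depend on $\theta$.
\end{proposition}
\begin{proof}
Double integrals below are taken over $x<y$ in $J$.

\emph{Step 1. The weight.} Choose a smooth $\omega>0$ on $(0,\infty)$ with $\omega(r)=r^{-2-\kappa}$ for $r\ge\theta$, whose exponent $s_\omega=-r\omega'/\omega$ satisfies
\[
1-\kappa\le s_\omega\le2+\kappa,\qquad |rs_\omega'|\le\kappa,\qquad s_\omega=1-\kappa\ \text{ for small }r .
\]
Then $\omega\le r^{-2-\kappa}$ and $\omega\le C_\theta r^{\kappa-1}$. Take $\zeta\in C_0^\infty(J)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{1/2}$, and put
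\[
W(x,y)=\zeta(x)^{12}\zeta(y)^{12}\omega(r),\qquad E(t)=\iint W\,G(a,b).
\]
For fixed $r$ we have $\int M^2\dd x\le r^2\int_Jv_x^2$, and $\int M^{30}\dd x\le C$ by \eqref{JN} and Jensen's inequality. Interpolation gives $\int M^9\dd x\le Cr^{3/2}(\int_Jv_x^2)^{3/4}$. Since $\kappa<1/4$,
\begin{equation}\label{Eb}
E\le C\iint\omega M^9\le C\Big(1+\int_Jv_x^2\Big).
\end{equation}

\emph{Step 2. The derivative of $E$.} Let $T=\p_x+\p_y$. The term $\gamma v_{xx}$ contributes $\gamma\iint W(G_aT^2a+G_bT^2b)$ to $E'$. As $G$ is convex and $Tr=0$, this is at most
\[
\gamma\iint W\,T^2G=\gamma\iint G\,T^2W\le C\gamma\iint\omega M^9 .
\]
Let $w=\eps v_{xx}+v_x^2$. The rest of the equation contributes
\[
\iint W\Big(-G_aw_{xx}(y)-G_bw_{xx}(x)+(G_a+G_b)\frac{w_x(y)-w_x(x)}r\Big).
\]
After integration by parts in $y$, the terms containing $w(y)$ become $-\iint w(y)\,\Xi$, where
\[
\Xi=\p_y\big(\p_y(WG_a)+W(G_a+G_b)/r\big).
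\]
No boundary terms arise at $y=x$, here or below, because $v$ is smooth and so $a,b=O(r)$.

On $\{W>0\}$ introduce
\[
D=r\p_y,\qquad p=rv_x(y),\qquad P=r^2v_{xx}(y),\qquad s=-D\log W,\qquad \sigma=Ds .
\]
Then $Da=p-a$, $Db=-a$ and $Dp=p+P$. So $D=p\p_a-X$ on functions of $(a,b)$, and
\[
r^2\Xi/W=(D-s-1)\big[(D-s+1)G_a+G_b\big]=G_{aa}P+\Pi,
\]
where
\[
\Pi=p^2G_{aaa}-2p(X+s)G_{aa}+\mathcal C_s-\sigma G_a .
\]
In this formula $X$ does not act on $s$. Also $r^2w(y)=\eps P+p^2$.

For any $f$ we have $Wr^{-4}(D-s-3)f=\p_y(Wr^{-3}f)$, which integrates to zero if $f=O(r^{10})$. We use this for $f=\frac13p^3G_{aa}$ and for the Lipschitz function $f=g^*(a,b)$. Almost everywhere,
\begin{align*}
(D-s-3)\big(\tfrac13p^3G_{aa}\big)&=p^2PG_{aa}+\tfrac13p^4G_{aaa}-\tfrac13p^3(X+s)G_{aa},\\
(D-s-3)g^*&=-\mathcal L_sg^* .
\end{align*}
Subtracting both expressions from $(\eps P+p^2)(G_{aa}P+\Pi)$, we obtain
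\[
\iint w(y)\,\Xi=\iint Wr^{-4}\mathcal R,\qquad \mathcal R=\cN^*_s(a,b,p)-\sigma G_ap^2+\eps P(G_{aa}P+\Pi).
\]
The terms containing $w(x)$ are the mirror image of these. They give $\tilde{\mathcal R}$, in which $a$ and $b$ are exchanged and $D,p,P$ are replaced by $\tilde D=-r\p_x$, $\tilde p=-rv_x(x)$ and $\tilde P=r^2v_{xx}(x)$, with $\tilde s,\tilde\sigma$ defined through $\tilde D$. Altogether,
\begin{equation}\label{dE}
E'\le-\iint Wr^{-4}(\mathcal R+\tilde{\mathcal R})+C\gamma\iint\omega M^9 .
\end{equation}

\emph{Step 3. Lower bounds.} Let $m=\min(\zeta(x),\zeta(y))$, and note that $s=s_\omega-12r\zeta'(y)/\zeta(y)$. If $r\le c_1m$ with a small universal $c_1$, then $s,\tilde s,\sigma,\tilde\sigma$ satisfy the hypothesis of Corollary \ref{cor:alg}. There \eqref{Gb} gives $\Pi^2+\tilde\Pi^2\le CM^6\cK$. Since $G_{aa},G_{bb}\ge0$, Young's inequality yields
\[
\mathcal R+\tilde{\mathcal R}\ge-C\eps^2M^6(P^2+\tilde P^2)\qquad\text{if }r\le c_1m .
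\]

If $r>c_1m$, we only use $1+|s|+|\sigma|^{1/2}\le C/m$. By \eqref{Gb} and Young's inequality, the term $\frac23p^4G_{aaa}$ absorbs both the cubic term of $\mathcal D_s$ and $\eps Pp^2G_{aaa}$, and we find
\[
\mathcal R\ge-C\eps^2M^6P^2-Cm^{-4}(|a|+|b|)^8(p^2+a^2+b^2).
\]
The same holds for $\tilde{\mathcal R}$ with $\tilde p,\tilde P$. In this region $Wr^{-4}m^{-4}\le Cm^8r^{-7}\le C$.

\emph{Step 4. Conclusion.} By \eqref{JN},
\[
|a|+|b|\le|\hat v(y)|+|\hat v(x)|+C\log\frac4r,\qquad M\le\hat v_+(y)+|\hat v(x)|+C\log\frac4r .
\]
Since $\omega\in L_q(0,2)$ for some $q>1$, another use of \eqref{JN} gives, for fixed $y$,
\[
\int\omega M^6\dd x\le C_\theta\big(1+\hat v_+(y)^6\big),\qquad \int(|a|+|b|)^j\dd x\le C_j(1+|\hat v(y)|)^j .
\]
The same bounds hold with $x$ and $y$ exchanged. Inserting Step 3 and \eqref{Eb} into \eqref{dE}, we get
\begin{equation}\label{dE2}
E'\le C_\theta\eps^2\int_J(1+\hat v_+^6)v_{xx}^2+C\int_J\big((1+|\hat v|)^8+\gamma\big)v_x^2+C(1+\gamma).
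\end{equation}

Choose $t_0\in[-1,0)$ with $\int_{t_0}^0(1+\gamma)=1$. Lemma \ref{lem:one} gives $\int_{t_0}^0(1+\gamma)\int_Jv_x^2\le C$. Hence $\int_Jv_x^2\le C$ at some time $t_1\in(t_0,0)$, and $E(t_1)\le C$ by \eqref{Eb}. Integrating \eqref{dE2} over $(t_1,0)$ and using Lemma \ref{lem:one} again, we obtain $E(0)\le C+C_\theta\eps$. Since $G\ge M^9/9$, it suffices to take $\eps_\theta\le1/C_\theta$.
\end{proof}

The viscous error could be controlled only because $\omega$ is integrable at $r=0$. This is why Lemma \ref{lem:alg} is needed for all $s\in[1,2]$, and not just at the critical value $s=2$.

\section{The critical bound}\label{sec:crit}
In this section $v$ is a smooth solution of \eqref{gen} with $\eps=1$ and any $\gamma\ge0$.

\subsection{Decay estimate}
\begin{lemma}[Decay of large oscillations]\label{lem:decay}
There are universal $\theta\in(0,1/4)$ and $A_0\ge1/\eps_1$ such that, if $v$ is smooth on $\overline{Q_R(z)}$, then
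\[
\osc\big(v(t),B_{\theta R}(x)\big)\le\tfrac12\max\big(A_0,[v]_{Q_R(z)}\big).
\]
\end{lemma}
\begin{proof}
Let $A$ be the maximum on the right. The function
\begin{equation}\label{resc}
(x',t')\mapsto A^{-1}v\big(x+Rx',\,t+R^4t'/A\big)
\end{equation}
satisfies \eqref{norm} and solves \eqref{gen} with $\eps=1/A$ and a rescaled $\gamma$. We call it $v$ again. Once $\theta$ is fixed we take $A_0=1/\eps_\theta$, so that Proposition \ref{prop:two} applies. We must show that $\osc(v(0),B_\theta)\le1/2$.

Let $\ell\ge5$ with $3\ell\theta\le1/2$. Take $\psi\in C_0^\infty(B_{2\ell\theta})$ with $0\le\psi\le1$, $\psi=1$ on $B_\theta$ and $|\psi''|\le C(\ell\theta)^{-2}$. Fix $r\in(\theta,5\theta)$ and put $y=x+r$ in \eqref{ab}. Then
\[
\int\psi(x)(a+b)\dd x=\int v(\xi)\Big(\psi(\xi)+\psi(\xi-r)-2\fint_{\xi-r}^\xi\psi\Big)\dd\xi .
\]
The bracket has mean zero, is supported in $B_{3\ell\theta}$, and is bounded by $C\ell^{-2}$. By \eqref{norm}, the integral is at most $C\theta/\ell$ in absolute value.

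Now $|v(y)-v(x)|=|a-b|\le2M-(a+b)$. By H\"older's inequality and Proposition \ref{prop:two},
\begin{align*}
\osc(v(0),B_\theta)&\le2\fint_{B_\theta}\fint_{2\theta}^{4\theta}|v(y)-v(x)|\dd y\dd x\\
&\le\frac C{\theta^2}\int_\theta^{5\theta}\!\!\int\psi\,(2M-a-b)\dd x\dd r\le C\ell^{8/9}\theta^{\kappa/9}+\frac C\ell .
\end{align*}
Choose $\ell$ large and then $\theta$ small.
\end{proof}

\subsection{Concluding the proof of the a priori bound}
We prove Theorem \ref{thm:main}(i). After a dilation by a factor arbitrarily close to one, we may assume that $v$ is smooth on $\overline Q$. Put $d(z)=\min(1-|x|,(1+t)^{1/4})$ and
\[
\Omega=\sup\big\{d(z)\osc(v(t),B_\rho(x)):z\in Q,\ \rho\le d(z)/2\big\}<\infty .
\]
If $\rho\ge\theta d(z)/4$, the oscillation is at most $N/\rho$. Otherwise let $R=\rho/\theta<d(z)/4$. On $Q_R(z)$ we have $d\ge\frac34d(z)$, so $[v]_{Q_R(z)}\le4\Omega/(3d(z))$. Lemma \ref{lem:decay} therefore gives
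\[
\Omega\le\max\big(4N/\theta,\ A_0/2,\ 2\Omega/3\big).
\]
Hence $\Omega\le C(1+N)$, and $[v]_{Q_{1/4}(z)}\le C(1+N)$ for $z\in Q_{1/2}$.

If $z'\in Q_{\theta R/2}(z)$ and $\rho\le\theta R/2$, then $Q_{\rho/\theta}(z')\subset Q_R(z)$. So Lemma \ref{lem:decay} also gives
\[
[v]_{Q_{\theta R/2}(z)}\le\tfrac12\max\big(A_0,[v]_{Q_R(z)}\big).
\]
Define $\alpha$ by $(\theta/2)^\alpha=1/2$. By iteration,
\begin{equation}\label{bmo}
[v]_{Q_R(z)}\le A_*+CNR^\alpha\qquad\text{for }z\in Q_{1/2},\ R\le1/4,
\end{equation}
with a universal $A_*\ge A_0$.

Let now $R\le1/16$ and $A=A_*+CN(4R)^\alpha$. Cover $(t-R^4,t]$ by at most $2A$ subintervals of $(t-(4R)^4,t]$ of length $(4R)^4/A$. On each of them, rescale as in \eqref{resc} with radius $4R$ and apply Lemma \ref{lem:one}. This bounds the integral of $v_{xx}^2$ over $B_{3R}(x)$ and that subinterval by $CA^2R(1+R^{-2}\int\gamma)$. Summing and using \eqref{GN}, we get
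\begin{equation}\label{en}
\cE(z,R)\le CA^5\Big(1+R^{-2}\int_{-1}^0\gamma\Big).
\end{equation}
For $\gamma=0$, estimates \eqref{bmo} and \eqref{en} give \eqref{main}.\qed

\medskip
Part (ii) follows from the same two estimates by approximation; see Appendix \ref{app:weak}.

\begin{proof}[Proof of Corollary \ref{cor:anc}]
Choose $z_n$ with $t_n\to T$ such that $\lambda_n=|v_x(z_n)|\to\infty$ and $|v_x|\le2\lambda_n$ for $t\le t_n$. Put
\[
V_n(x,t)=v(x_n+x/\lambda_n,\,t_n+t/\lambda_n^4)-v(z_n).
\]
Since $|\p_xV_n|\le2$ for $t\le0$, Theorem \ref{thm:BOS} applies on all cylinders of a fixed small radius, so the $\p_xV_n$ are equicontinuous. By the equation, smooth local means of $V_n$ are uniformly Lipschitz in time. A subsequence thus converges locally uniformly, together with its slopes, to a solution $V$. The limit inherits \eqref{LEI}, so it is smooth by Theorem \ref{thm:BOS}. Finally, \eqref{main} with $R=O(1/\lambda_n)$ gives $[V(t)]_\RR\le A_*$.
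\end{proof}

\section{Higher integrability}
Here we deduce Corollary \ref{cor:hi} from \eqref{main2}.

By \eqref{main2} and \eqref{EI}, $[v(t)]_\RR$ is bounded for $t\ge\tau$. Letting $R\to\infty$ in \eqref{GN}, we get $v_x\in L_4(\RR\times(\tau,\infty))$. Hence $v\in L_2(\tau,t;H^2)$ and $v_t\in L_2(\tau,t;H^{-2})$, so we may test \eqref{SGM} with $v$. Since $\int v_x^2v_{xx}=0$, this gives the energy equality between $\tau$ and $t$. Now let $\tau\to0$.

The other claims follow by hole filling. Put
\[
H(\lambda,\tau)=\int_{\{t>\tau,\ |v_x|>\lambda\}}v_x^4,\qquad Z=\{z:t\ge\tau,\ I(z,R)\ge\eps_*\},
\]
where $2R\le R_\tau$ and $R^4<\tau$. The function $I(\cdot,R)$ is continuous. So if $I(z,R)<\eps_*$, Theorem \ref{thm:BOS} applies at a slightly later centre, and near $z$ the solution is smooth with $|v_x|\le C_*/R$. Therefore $Z$ contains $\mathcal S\cap\{t\ge\tau\}$ and almost all points with $t\ge\tau$ and $|v_x|>C_*/R$.

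Take a maximal disjoint family $Q_R(z_1),\dots,Q_R(z_n)$ with $z_i\in Z$. It is finite because $v_x\in L_4$. The cylinders $Q_{2R}(x_i,t_i+R^4)$ cover $Z$. Fix $\Lambda\ge\max(2,C_*)$ with $2\Lambda^{-3}+M_*/\Lambda\le\eps_*/2$. By \eqref{main2},
\begin{equation}\label{h1}
H(\Lambda/R,\tau)\le2M_*Rn .
\end{equation}
The sets where $R|v_x|\le1/\Lambda$ and where $R|v_x|>\Lambda$ together contribute at most $\eps_*/2$ to $I(z_i,R)$. So the integral of $v_x^4$ over the rest of $Q_R(z_i)$ is at least $\eps_*R/(2\Lambda)$. Summing over $i$,
\begin{equation}\label{h2}
cRn\le H\big(1/(\Lambda R),\tau-R^4\big)-H(\Lambda/R,\tau).
\end{equation}

Combining \eqref{h1} and \eqref{h2}, we find a universal $\vartheta<1$ such that
\[
H(\Lambda/R,\tau)\le\vartheta\,H\big(1/(\Lambda R),\tau-R^4\big).
\]
We iterate this along $R,\Lambda^2R,\Lambda^4R,\dots$, up to a fixed radius so small that \eqref{main2} applies and the time shifts sum to less than $\tau/2$. It follows that $H(\lambda,\tau)=O(\lambda^{-2\delta})$ as $\lambda\to\infty$, for every $\tau>0$, with a universal $\delta\in(0,1/2)$. Hence $v_x\in L_{4+\delta}(\RR\times(\tau,\infty))$, and \eqref{h2} gives $n=O(R^{2\delta-1})$.\qed

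\section{Appendices}

\subsection{Construction of the weak solutions}\label{app:weak}
\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Take $v_0^n\in C_0^\infty(\RR)$ with $v_0^n\to v_0$ in $L_2$ and $\|v_0^n\|_2\le\|v_0\|_2$. We solve \eqref{gen} with datum $v_0^n$, $\eps=1$ and
\[
\gamma(t)=\gamma_n(t)=\tfrac1n\|v_{xx}(t)\|_2^2 .
\]
The nonlinear terms are locally Lipschitz from $H^k$ to $H^{k-3}$ for $k\ge2$. The usual contraction argument for the biharmonic heat semigroup therefore gives a smooth solution, which exists as long as its $H^2$ norm stays bounded. By integration by parts and the Gagliardo--Nirenberg inequality, this solution satisfies \eqref{EI} and
\begin{align*}
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|v_x\|_2^2+\|v_{xxx}\|_2^2+\tfrac1n\|v_{xx}\|_2^4&=\int v_{xx}^3\le\|v_{xxx}\|_2^2+C\|v_{xx}\|_2^{10/3},\\
\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|v_{xx}\|_2^2+\|v_{xxxx}\|_2^2&\le5\int v_{xx}v_{xxx}^2\le\|v_{xxxx}\|_2^2+C\|v_{xx}\|_2^{8/3}\|v_{xx}\|_2^2 .
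\end{align*}
The first line bounds $\int_0^T\|v_{xx}\|_2^4$ for finite $T$. The second then bounds $\|v_{xx}\|_2$ by Gronwall's lemma. So the solution $v^n$ is global, and \eqref{EI} gives
\begin{equation}\label{gam}
\int_0^\infty\gamma_n\le\|v_0\|_2^2/n\to0 .
\end{equation}

On bounded time intervals, $v^n$ is bounded in $L_\infty L_2\cap L_2H^2$ and $v^n_t$ is bounded in $L_1H^{-3}$. By interpolation, $v^n$ is bounded in $L_{10}$ and $v^n_x$ in $L_{10/3}$. The Aubin--Lions--Simon lemma gives a subsequence with $v^n\to v$ and $v^n_x\to v_x$ locally in $L_3$, and with $v^n(t)\to v(t)$ locally in $L_2$ for almost every $t$.

Each $v^n$ satisfies \eqref{LEI} with the additional term $\frac12\iint\gamma_n(v^n)^2\phi_{xx}$ on the right. By \eqref{gam} this term vanishes in the limit, and so does the additional term in the weak formulation. Hence $v$ is an energy weak solution that is suitable on every cylinder.

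Let $t\ge\tau$ and $\rho=\tau^{1/4}/2$. We rescale $Q_\rho(z)$ to $Q$ and apply \eqref{bmo} and \eqref{en} to $v^n$, with $N\le C\rho^{-1/2}\|v_0\|_2$. For fixed $R$, the term with $\gamma_n$ in \eqref{en} tends to zero. Lower semicontinuity now gives \eqref{main2}. The bound on the oscillation extends from almost every time to every time by weak continuity.
\end{proof}

\subsection{Proof of Lemma \ref{lem:alg}}\label{app:alg}
Let $\Sigma=\cN_s(a,b,p)+\cN_s(b,a,\tilde p)$. Both sides of the inequality are homogeneous of degree ten and vanish if $M=0$. By symmetry we may assume that $b>0$ and $a\le b$. Put $\varsigma=2-s\in[0,1]$, and note that $k_2\le128/7$. The function
\[
n_0(s)=\min_\xi\big(k_1\xi^2-8\xi+\tfrac45(13+s)\big)=\tfrac45(13+s)-16/k_1
\]
is concave, with $n_0(1)=7$ and $n_0(2)=52/9$. Hence $n_0\ge5.77+1.2\varsigma$.

\subsubsection{The case $a\le-b$}
Take $b=1$. Then $h\le0$, and \eqref{N} gives $\cN_s(a,1,p)\ge0$ and $\cN_s(1,a,\tilde p)\ge n_0$.

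\subsubsection{The case $-b<a\le b/2$}
Take $b=1$ and write $S=1+a=2h$, so that $0<h\le3/4$.

We first eliminate $\tilde p$. In $\cN_s(1,a,\tilde p)$ we have $p_2-p_1=\frac5{28}(7+sa)$. Since $1+h^6\le25/21$,
\[
K(\tilde p-p_1)^2+Kh^6(\tilde p-p_2)^2\ge\frac{25}{21}\,\frac{h^6}{1+h^6}(7+sa)^2\ge h^6(7+sa)^2 .
\]
Moreover $a_+^7(8+3a)\le h^6/2$, because $a\le2h/3$ and $a\le1/2$. We also have
\[
(7+sa)^2\ge9.84+5.34h+75.05h^2\ge\tfrac4{21}(7+2h)^2+\tfrac{128}7h^2+\tfrac12+56h^2 .
\]
For the first inequality, use $7+sa\ge5+4h$ if $h\le1/2$ and $7+sa\ge6+2h$ if $h\ge1/2$. The resulting differences are concave quadratics, positive at the endpoints.

So the first three terms of \eqref{N} for $\cN_s(1,a,\tilde p)$ sum to at least $(k_1+56h^8)\tilde p^2$. Its coefficient $L$ lies in $[0,8+257h^9]$. The terms containing $\tilde p$ are therefore at least
\[
-\frac{16}{k_1}-\frac{257^2}{224}h^{10}\ge-\frac{16}{k_1}-\frac3{10}S^{10}.
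\]
The last summand of $U$ in $\cN_s(1,a,\tilde p)$ is nonnegative, and we drop it. The terms of $\cN_s(a,1,p)$ containing $a_+$ sum to at least $n_0a_+^{10}$, and we drop them too. The middle summands of the two functions $U$ add up to $\frac1{10}(13+s)S^{10}$.

For a parameter $m>0$ we now use
\[
Kh^6p^2(p-p_2)^2\ge2mh^4p(p-p_2)-m^2h^2/K .
\]
This gives $\Sigma\ge\sR p^2-\sB p+\sV$, where
\begin{align*}
\sR&=2mh^4-(8a+s+1)-h^6\big(\tfrac4{21}Y^2+k_2h^2\big),\qquad \sB=\tfrac57mh^4Y+2+256h^9,\\
\sV&=n_0+\tfrac1{10}(10+s)S^{10}+18a^2+(28+2s)a+6+2s-\tfrac3{112}m^2h^2 .
\end{align*}
It remains to show that $\sR>0$ and $\sV-\sB^2/(4\sR)\ge c$.

\emph{If $a\le0$}, take $m=36$. Here $Y=(14+s)h-7$, and $\frac4{21}Y^2+k_2h^2\le10$ by convexity in $h$. Hence
\begin{gather*}
\sR\ge72h^4-16h+5-10h^6,\qquad 0<\sB\le\tfrac{180}7h^4(16h-7)+2+256h^9,\\
\sV\ge1.77-8h+37.28h^2+1.1S^{10}+\varsigma(1.2-4h).
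\end{gather*}
The bound for $\sR$ is convex, with its minimum point in $(0.38,0.39)$. The bound for $\sB$ is at most $2$ for $h\le0.42$ and increases afterwards. The bound for $\sV$ is at least $1.77-16/37.28$ for $h\le0.3$ and increases afterwards. This yields the following table.
\[
\begin{array}{c|cccc}
h&(0,0.3]&[0.3,0.42]&[0.42,0.46]&[0.46,0.5]\\\hline
\sR\ge&0.77&0.38&0.46&0.76\\
\sB\le&2&2&2.66&4.11\\
\sV\ge&1.34&2.72&4.5&5.8
\end{array}
\]
In each column $\sV-\sB^2/(4\sR)\ge0.04$.

\emph{If $0\le a\le1/2$}, take $m=32$. Now $0<Y=1+8a-\varsigma S/2$, so
\[
\sR\ge4S^4-8a-3-\tfrac1{336}S^6(1+8a)^2-\tfrac1{14}S^8,\qquad 0<\sB\le\tfrac{10}7S^4(1+8a)+2+\tfrac12S^9 .
\]
Multiply the first bound by $5.6$ and subtract the second. The result is a polynomial in $a$ whose coefficients of $1,a,a^2$ are positive and whose other coefficients are negative. At $a=1/2$ it exceeds $59.2-57.4>0$, so it is positive on $[0,1/2]$ by Descartes' rule of signs. Thus $\sR>0$ and $\sB^2/(4\sR)\le1.4\,\sB$.

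Next,
\[
\sV-1.4\,\sB\ge\Phi(a)+\varsigma\big(1.2-2S+S^5-\tfrac1{10}S^{10}\big),
\]
where
\[
\Phi(a)=12.97+32a+18a^2-\tfrac{48}7S^2+S^9(0.5+1.2a)-2S^4(1+8a).
\]
The factor of $\varsigma$ is at least $-0.9$, since $2S\le3$ and $\xi-\xi^2/10\ge0.9$ for $\xi=S^5\in[1,9]$. Expanding $\Phi$, whose coefficients beyond $a^5$ are positive, we get
\[
\Phi(a)\ge1+\big(3.4-36.1a^2+97a^4\big)+\big(0.2-19a^3+198a^5\big)\ge1 .
\]
Indeed, the first bracket has negative discriminant in $a^2$, and the second is positive at its minimum point $a^2=57/990$. Hence $\Sigma\ge0.1$.

\subsubsection{The case $b/2\le a\le b$}
Here we normalise $h=1$, and estimate $\cN_s(a,b,p)$ for $a=1+e$, $b=1-e$ and any $|e|\le1/3$. Using $a^6(p-p_1)^2\ge\frac32a^3(p-p_1)-\frac9{16}$ and completing the square, we get
\[
\cN_s\ge Kp^2(p-q)^2+\Gamma p^2-Lp+U,
\]
where
\begin{gather*}
0<q=\tfrac52a-\tfrac34a^3+\tfrac5{14}s\le\bar q:=1.757+\tfrac5{14}s,\\
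\Gamma=k_1a^8+10a^3(7a+sb)-21(1+a^6)-\tfrac4{21}(7a+s)^2-k_2-b^7\big(8a+(s+1)b\big).
\end{gather*}
The function $\Gamma$ is concave in $s$, and
\begin{align*}
\Gamma|_{s=2}&=\big(\tfrac{41}7-\tfrac{85}3e^2-295e^4+79e^6+\tfrac{53}7e^8\big)+e\big(\tfrac{1838}7+244e^2+74e^4-\tfrac{24}7e^6\big),\\
\Gamma|_{s=1}&=\big(\tfrac{148}{21}+\tfrac{103}3e^2-\tfrac{385}3e^4+\tfrac{425}3e^6+\tfrac{206}{21}e^8\big)+e\big(\tfrac{1730}7+\tfrac{832}3e^2+\tfrac{262}3e^4-\tfrac{32}{21}e^6\big).
\end{align*}
For $s=2$ the first bracket is at least $-1$ and the second lies in $[261,291]$. For $s=1$ the first is at least $7$ and the second lies in $[247,280]$. Therefore $\Gamma\ge276e-6$ for all $s\in[1,2]$.

Put $\mu=53-138e>0$, so that $2\mu+\Gamma\ge100$. From $Kp^2(p-q)^2\ge2\mu p(p-q)-\mu^2/K$ we obtain
\begin{equation}\label{c3}
\cN_s\ge U-\tfrac3{112}\mu^2-\tfrac1{400}(2\mu\bar q+L)^2 .
\end{equation}
We add \eqref{c3} for $e=-d$ and $e=d$, where $0\le d\le1/3$. The right-hand side is concave in $s$, so it suffices to treat $s=1$ and $s=2$.

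The sum of the two functions $U$ is a polynomial in $d^2$ with positive coefficients, which begins with
\[
112(13+s)+(3456+360s)d^2+(8736+1344s)d^4 .
\]
The two terms $\frac3{112}\mu^2$ sum to at most $150.5+1020.3d^2$. By convexity, $L\le266+51d$ for $e=-d$ and $L\le266+290d$ for $e=d$. So the two values of $2\mu\bar q+L$ are at most $529+734d$ and $529-392d$ if $s=2$, and at most $491+635d$ and $491-293d$ if $s=1$. The resulting lower bounds for $\Sigma$ are
\begin{align*}
s=2:&\quad130-905d+1424d^2+11424d^4\ge114-905d+2224d^2,\\
s=1:&\quad212-840d+1573d^2,
\end{align*}
where we used $(100d^2-4)^2\ge0$. Both quadratics have negative discriminant. Since $M\le4/3$, the lemma follows.\qed

\end{document}
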